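# Path-by-path well-posedness of fractional SDEs up to and including the critical Ladyzhenskaya–Prodi–Serrin line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H<1/2$. We prove strong existence and path-by-path uniqueness, simultaneously for all initial data, for $dY=b(t,Y)\,dt+dB$ with $b\in L^q_tL^p_x$, $p,q<\infty$ and $Hd/p+1/q\le 1-H$. One further condition is assumed, and it is automatic if $p\ge 1/(1-H)$ or $q\le2$. In these ranges this proves a conjecture of Galeati and Gerencsér and extends it to the critical line, beyond which uniqueness fails. We also treat the transport equation and small drifts in critical Morrey spaces.

## 1. Introduction

Fix $d\ge1$ and $H\in(0,\frac12)$, and put $r=1/(1-H)\in(1,2)$. Let $b:[0,1]\times\mathbb R^d\to\mathbb R^d$ be Borel, extended by zero to other times. For a fixed realisation of $B$, a *solution* on a closed interval $I\subset[0,1]$ is a continuous path $Y$ with $b(\cdot,Y)\in L^1(I)$ and
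$$Y_t-Y_s=\int_s^t b(u,Y_u)\,du+B_t-B_s,\qquad s,t\in I. \tag{1.1}$$
No adaptedness is required. Equivalently, $\psi=Y-B$ solves
$$\dot\psi_t=b^*(t,\psi_t),\qquad b^*(t,x)=b(t,x+B_t). \tag{1.2}$$

### Known results

Path-by-path uniqueness goes back to Davie [D] for Brownian motion. Amine, Mansouri and Proske [AMP] proved it for (1.1), uniformly in the initial point, for bounded $b\in L^1_xL^\infty_t$ and $H<\frac1{2(d+2)}$. They applied it to the transport equation.

For $b\in L^q_tL^p_x$, scaling suggests the following analogue of the Krylov–Röckner condition [KR]:
$$\frac{Hd}p+\frac1q<1-H. \tag{1.3}$$
The best results known to me are these.

* Following Catellier–Gubinelli [CG] and Lê [L1], Galeati and Gerencsér [GG] proved path-by-path well-posedness when $\frac{Hd}p+\frac1{\min(q,2)}<1-H$. They conjectured strong well-posedness under (1.3) [GG, Example 1.2].
* Butkovsky, Lê and Matsuda [BLM, Theorem 2.1] proved strong existence and path-by-path uniqueness under (1.3) and the two further conditions
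$$p\ge2Hd,\qquad\quad Hd\Big(\frac1p-\frac12\Big)<\Big(1-\frac pq\Big)\Big(\frac12-H\Big)\ \text{ if }p\le r\text{ and }q>2. \tag{1.4}$$
They also constructed a Hölder semiflow, and asked whether the factor $1-p/q$ can be dropped.
* Gu and Yu [GY] proved strong existence under (1.3) for $2\le p,q<\infty$, and left uniqueness open. They showed that the uniform Novikov condition can fail when $p<2Hd$.

For Brownian motion, strong solutions with critical drifts have been constructed using parabolic PDE [K, RZ, LZ]. I know of no such result for $H<1/2$.

### New results

We use the uniformly local norms
$$\|f\|_p=\sup_x\|f\|_{L^p(x+\mathbb B_1)},\qquad \|f\|_{p,q;I}=\Big(\int_I\|f(t)\|_p^q\,dt\Big)^{1/q},\qquad \|f\|_{p,q}=\|f\|_{p,q;[0,1]},$$
where $\mathbb B_R=\{|x|\le R\}$. A *flow* is a jointly continuous family $\Phi_{s,t}(x)$, $s,t\in[0,1]$, with $\Phi_{s,s}=\mathrm{id}$ and $\Phi_{u,t}\circ\Phi_{s,u}=\Phi_{s,t}$ for all $s,u,t$ in any order. Thus each $\Phi_{s,t}$ is a homeomorphism of $\mathbb R^d$.

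**Theorem 1.** *Let $p,q\in[1,\infty)$ satisfy*
$$\text{(A)}\quad \frac{Hd}p+\frac1q\le1-H,\qquad\qquad \text{(B)}\quad Hd\Big(\frac1p-\frac12\Big)<\frac12-H,$$
*and let $\|b\|_{p,q}<\infty$. Almost surely there is a flow $\Phi$ with the following properties.*

1. *For all $(s,x)$, the path $t\mapsto\Phi_{s,t}(x)$ is a solution on $[0,1]$.*
2. *Every solution $Y$ on every interval $I$ satisfies $Y_t=\Phi_{s,t}(Y_s)$ for $s,t\in I$.*
3. *$\sup_{s,t}\|\Phi_{s,t}\|_{W^{1,m}(\mathbb B_R)}<\infty$ for all finite $m$ and $R$.*

*Moreover, $\Phi_{s,t}$ is a measurable function of the increments of $B$ between $s$ and $t$. In particular, strong existence and pathwise uniqueness hold.*

Given (A), condition (B) is automatic if $q\le2$ or $p\ge r$, and hence for all $p\ge2$. It also follows from (1.3) and (1.4). Under (1.3), infinite exponents can be replaced by large finite ones. So Theorem 1 covers all the Lebesgue drifts listed above. It removes the condition $p\ge2Hd$, answers the question of [BLM] as regards existence and uniqueness, and includes the critical line.

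**Condition (A) is optimal.** The following is a variant of the examples in [GG]. If (A) fails, choose $c\in(0,H)$ with $cd/p+1/q>1-c$. Let $b(t,x)=\pm ct^{c-1}e_1$ when $|x\mp t^ce_1|<t^c/2$, and $b=0$ otherwise. Then $b\in L^q_tL^p_x$. Since $|B_t|=o(t^c)$ as $t\downarrow0$, both paths $\pm t^ce_1+B_t$ are solutions near $t=0$.

**Corollary 2.** *In Theorem 1 assume $p>1$. Almost surely, for every $u_0\in C^1(\mathbb R^d)$, the equation*
$$\partial_tu+b^*\cdot\nabla u=0,\qquad u(0)=u_0,$$
*has exactly one distributional solution in $C([0,1]\times\mathbb R^d)\cap\bigcap_{m<\infty}L^\infty(0,1;W^{1,m}_{\rm loc})$.*

The next theorem includes the critical case $q=\infty$. For $\rho\in(r,2]$ and an interval $I$ of length $h$, put
$$\langle f\rangle_h=\sup_x\Big(h^{-Hd}\int_{|y-x|\le h^H}|f(y)|^\rho dy\Big)^{1/\rho},\qquad \mathcal M(f;I)=h^{1-H}\Big(\frac1h\int_I\langle f(t)\rangle_h^\rho\,dt\Big)^{1/\rho}.$$

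**Theorem 3.** *Let $\rho\in(r,2]$, $\lambda\in(1,r)$ and $\alpha\in(0,1)$. There is $\varepsilon_*=\varepsilon_*(d,H,\rho,\lambda,\alpha)>0$ with the following property. Suppose that, for some $h_0\in(0,1]$, we have $\mathcal M(b;I)\le\varepsilon_*$ whenever $|I|\le h_0$. Then the conclusions of Theorem 1 hold with two changes:*

* *in 1 and 2, "solution" means a solution with $b(\cdot,Y)\in L^\lambda$;*
* *3 is replaced by local $\alpha$-Hölder continuity of $\Phi_{s,t}$, uniformly in $s,t$.*

Suppose $Hd>1$, which is (B) for the critical exponent $p=Hd/(1-H)$, and take $r<\rho<\min(p,2)$. Theorem 3 then applies to every $b\in L^p(\mathbb R^d)$ or $b\in C([0,1];L^p)$, with no smallness assumption. It also applies when $|b(t,x)|\le\varepsilon|x|^{1-1/H}$ with $\varepsilon$ small.

For example, take $H=\frac14$, $d=6$ and $b\in L^p(\mathbb R^6)$. Then [GG] needs $p>6$ and [BLM] needs $p\ge3$. Theorem 1 covers $p>2$, and Theorem 3 covers the critical value $p=2$.

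I do not decide whether (B) is necessary, whether $\lambda=1$ is allowed in Theorem 3, or what happens at $(p,q)=(\infty,r)$.

### Method

The new ingredient is Proposition 5. We cut a trajectory at stopping times, so that on each step both the derivative of the flow and the Cameron–Martin norm of the drift are bounded by constants. Girsanov's theorem is applied to only two consecutive steps at a time, so no Novikov condition is needed. It shows that step lengths tend to grow geometrically. Hence there are only $o(\log M)$ steps for a mollified drift of size $M$, and the Lipschitz constant of its flow is $M^{o(1)}$. This loss is beaten by the polynomially small mollification error.

Several other ideas are borrowed. The treatment of the linearised equation as a Young equation is from [L1, GG]. Lemma 4 is a stochastic sewing estimate which, as in [BLM], uses the randomness of the conditional mean of $B$. Greedy partitions were used for rough equations in [CLL]. Section 4 follows ideas of [D, CG, S, ALL].

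## 2. Preliminaries

We use the following standard facts. For (T1)–(T3) see [FV]; for (T2) see also [GG, Appendix B].

* **(T1)** (Garsia–Rodemich–Rumsey.) If $U$ is continuous and $1/\rho<\beta<1$, then
$$|U_t-U_s|^\rho\le C|t-s|^{\rho\beta-1}\iint_{[s,t]^2}\frac{|U_{u'}-U_u|^\rho}{|u'-u|^{1+\rho\beta}}\,du\,du'.$$
* **(T2)** If $\beta>\frac12$ and a matrix path $U$ has $1/\beta$-variation at most $c$, then solutions of $dJ=dU\,J$ satisfy $|J_t|\le C(c,\beta,d)|J_s|$ for all $s,t$.
* **(T3)** (Young.) Let $w_1,w_2$ be continuous and superadditive, and let $\mu,a>0$ with $\mu+a>1$. Suppose $|A_{s,t}-A_{s,u}-A_{u,t}|\le w_1(s,t)^\mu w_2(s,t)^a$ for $s\le u\le t$. Then every Riemann sum of $A$ over $[s,t]$ is within $Cw_1(s,t)^\mu w_2(s,t)^a$ of $A_{s,t}$.
* **(T4)** [vBE] Martingale differences satisfy $\mathbb E|\sum\xi_i|^\rho\le C\sum\mathbb E|\xi_i|^\rho$ for $1<\rho\le2$.
* **(T5)** (John–Nirenberg; see [L2].) Suppose $U$ is continuous and adapted, and $\mathbb E_u|U_{u'}-U_u|\le c$ for all $s\le u\le u'\le t$. Then $\|U_t-U_s\|_{L^m(\Omega)}\le C_mc$ for all $m<\infty$.

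The almost sure properties that we establish concern only the path $B|_{[0,1]}$. We may therefore assume that
$$B_t=c_H\int_{\mathbb R}\big[(t-u)_+^{H-1/2}-(-u)_+^{H-1/2}\big]dW_u,$$
where $W$ is a two-sided Brownian motion with filtration $(\mathcal F_t)$. We write $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$. Put
$$G_t=c_H\int_0^t(t-u)^{H-1/2}dW_u,\qquad P_tf=\mathbb Ef(\cdot+G_t).$$
For a bounded stopping time $\sigma\ge0$,
$$B_{\sigma+t}=g_t+G^\sigma_t,\qquad t\ge0. \tag{2.1}$$
Here $g$ is a continuous $\mathcal F_\sigma$-measurable path, and $G^\sigma$ is built like $G$ from $W^\sigma=W_{\sigma+\cdot}-W_\sigma$. To see this, integrate by parts to write $G$ as a linear functional of the path $W$, and split $W$ at $\sigma$.

Fix exponents
$$1<\rho\le2,\qquad 1/\rho<\gamma\le1-H. \tag{2.2}$$
For $|I|=h\le1$ define
$$\mathcal N(f;I)=\sup_{0<\tau\le h}\tau^{1-H-\gamma}h^{\gamma-1/\rho}\Big(\int_I\langle P_\tau f(t)\rangle_h^\rho\,dt\Big)^{1/\rho}.$$
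The norm $\langle\cdot\rangle_h$ is translation invariant, so $\langle k*f\rangle_h\le\|k\|_{L^1}\langle f\rangle_h$.

For Theorem 3 we take $\gamma=1-H$, so that $\mathcal N\le\mathcal M$.

For Theorem 1 we take $\rho=\min(q,2)$ and $\gamma=1-H-Hd(\frac1p-\frac1\rho)_+$. The inequality $\gamma>1/\rho$ follows from (B) if $\rho=2$, and from (A) and $p<\infty$ if $\rho=q$. Hölder's inequality (for $p\ge\rho$) and the heat kernel estimate (for $p<\rho$) give
$$\langle P_\tau f\rangle_h\le C\tau^{\gamma+H-1}h^{-Hd/\max(p,\rho)}\|f\|_p.$$
By Hölder's inequality in time and (A),
$$\mathcal N(f;I)\le Ch^{1-H-Hd/p-1/q}\|f\|_{p,q;I}\le C\|f\|_{p,q;I}. \tag{2.3}$$

Call $f$ *regular* if $\int_0^\infty\|f(t)\|_{C^2_b}^\rho\,dt<\infty$.

**Lemma 4.** *Let $f$ be regular, $g$ a deterministic continuous path, $h\le1$, and $K\ge2$ an integer. Suppose $\mathcal N(f;I)\le\varepsilon$ for all $I\subset[h,Kh]$ of length $h$. For $k=0,1$ put*
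$$U^k_t=\int_0^t\nabla^kf(u,g_u+G_u)\,du,\qquad \gamma_k=\gamma+(1-k)H.$$
*Then*
$$\|U^k_{2h}-U^k_h\|_{L^\rho(\Omega)}\le C\varepsilon h^{(1-k)H}, \tag{2.4}$$
$$\int_h^{Kh-z}\mathbb E|U^k_{s+z}-U^k_s|^\rho\,ds\le C_K\varepsilon^\rho z^{\rho\gamma_k}h^{1-\rho\gamma},\qquad 0<z\le(K-1)h. \tag{2.5}$$

*Proof.* Let $F_u=\nabla^kf(u,g_u+G_u)$. For $u\ge h$ and $\tau\le h/2$,
$$\mathbb E_{u-\tau}F_u=(\nabla^kP_\tau f)(u,g_u+\mathbb E_{u-\tau}G_u).$$
The vector $\mathbb E_{u-\tau}G_u$ is an isotropic Gaussian with variance $c(u^{2H}-\tau^{2H})\ge c'h^{2H}$. Bounding its density on cubes of diameter $h^H$ gives
$$m_\tau(u):=\|\mathbb E_{u-\tau}F_u\|_{L^\rho(\Omega)}\le C\langle\nabla^kP_\tau f(u)\rangle_h\le C\tau^{-kH}\langle P_{\tau/2}f(u)\rangle_h.$$
Hence
$$\|m_\tau\|_{L^\rho(h,Kh)}\le C_K\varepsilon\,\tau^{\gamma_k-1}h^{1/\rho-\gamma}. \tag{2.6}$$

Let $[s,s+z]\subset[h,Kh]$ and $\tau_n=2^{-n}z/(2K)$. Write
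$$F_u=\mathbb E_{u-\tau_0}F_u+\sum_{n\ge1}(\mathbb E_{u-\tau_n}-\mathbb E_{u-\tau_{n-1}})F_u .$$
Fix $n\ge1$, put $a_i=s+i\tau_{n-1}$, and let $\xi_i$ be the integral of the $n$-th summand over $[a_i,a_{i+1}]$. Then $\xi_i$ is $\mathcal F_{a_{i+1}}$-measurable, $\mathbb E_{a_{i-1}}\xi_i=0$, and $\mathbb E|\xi_i|^\rho\le C\tau_n^{\rho-1}\int_{a_i}^{a_{i+1}}m_{\tau_n}^\rho$.

Apply (T4) separately to the even and the odd $i$, and apply Hölder's inequality to the term $\mathbb E_{u-\tau_0}F_u$. This gives
$$\|U^k_{s+z}-U^k_s\|_{L^\rho(\Omega)}\le C_K\sum_{n\ge0}\tau_n^{1-1/\rho}\|m_{\tau_n}\|_{L^\rho(s,s+z)}.$$
Since $\gamma_k>1/\rho$, the bound (2.6) with $K=2$ yields (2.4). For (2.5), take the $L^\rho(ds)$ norm and use (2.6) together with $\int\|m\|^\rho_{L^\rho(s,s+z)}ds\le z\|m\|^\rho_{L^\rho(h,Kh)}$. ∎

## 3. The derivative of the flow

For regular $b$, equation (1.2) has a classical flow $\Psi$. Given $x$, a horizon $T\ge1$ and a Borel function $v\ge0$, put
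$$X_t=\Psi_{0,t}(x)+B_t,\qquad J_{s,t}=\nabla\Psi_{s,t}(\Psi_{0,s}(x)),$$
$$\mathcal J(x)=\max\Big(\sup_{s,t\in[0,T]}|J_{s,t}|,\ \int_0^Tv(t,X_t)^r\,dt\Big).$$
The function $v$ is needed only for Theorem 3. For Theorem 1 we take $v=0$.

**Proposition 5.** *For every $m\ge1$ there is $\varepsilon=\varepsilon(m,d,H,\rho,\gamma)\in(0,1]$ with the following property. Let $h_0\in(0,1]$ and $M\ge1$, and assume*
$$\int_0^\infty\|b(t)\|_{C^2_b}^\rho dt\le M^\rho,\qquad v\le M,\qquad \mathcal N(b;I),\ \mathcal M(v;I)\le\varepsilon\ \text{ for }|I|\le h_0. \tag{3.1}$$
*Then $\mathbb E\mathcal J(x)^m\le CM$, where $C$ depends only on $m,d,H,\rho,\gamma,h_0,T$. If $b$ and $v$ vanish for $t<2h_0$, then $\mathbb E\mathcal J(x)^m\le C$.*

*Proof.* Let $\beta=\frac12(\gamma+\frac1\rho)$, $\beta_k=\beta+(1-k)H$ and $\kappa=\rho\beta-1$. Then
$$\tfrac12<\beta_k<1,\qquad \kappa>0,\qquad 1<r(1+\kappa)<\rho.$$
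For a continuous path $Z$ put
$$w^Z(s,t)=\sum_{k=0}^1\iint_{[s,t]^2}\frac{\big|\int_u^{u'}\nabla^kb(\cdot,Z)\big|^\rho}{|u'-u|^{1+\rho\beta_k}}\,du\,du'+\int_s^tv(u,Z_u)^{r(1+\kappa)}du.$$
This function is continuous and superadditive. Since $\beta_k<1$, Hölder's inequality and Fubini's theorem give
$$w^Z(s,t)\le C_1M^2\qquad\text{if }t-s\le1. \tag{3.2}$$

For deterministic $g$, $h\le h_0$ and an integer $K\ge2$, we claim that
$$\mathbb E\,w^{g+G}(h,Kh)\le C_K\,\varepsilon\,h^{-\kappa}. \tag{3.3}$$
For the double integrals, integrate (2.5) against $z^{-1-\rho\beta_k}dz$ and use $\beta<\gamma$. For the last term, note that $\mathbb Ev(u,g_u+G_u)^\rho\le C\langle v(u)\rangle_h^\rho$ for $u\ge h$. By Jensen's inequality its expectation is at most $C_Kh(\varepsilon h^{H-1})^{r(1+\kappa)}\le C_K\varepsilon h^{-\kappa}$. The bound (3.3) also holds after any forward time shift of $b$ and $v$.

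**Step 1: admissible intervals.** Call $[s,t]$ *admissible* if $\Delta^\kappa w^X(s,t)\le1$, where $\Delta=t-s$. On such an interval, Hölder's inequality gives $\int_s^tv(u,X_u)^rdu\le1$.

Let $U^k$ be the primitive on $\mathbb R$ of $1_{[s,t]}\nabla^kb(\cdot,X)$. Let $\bar w(u,u')$ be $\Delta^\kappa w^X$ evaluated on $[u,u']\cap[s,t]$. Then $\bar w$ is superadditive and at most $1$. By (T1), for all $u\in\mathbb R$ and $z>0$,
$$|U^k_u-U^k_{u-z}|\le C\Delta^{(1-k)H}\min(z/\Delta,1)^{(1-k)H+\kappa/\rho}\,\bar w(u-z,u)^{1/\rho}. \tag{3.4}$$

Take $k=1$. Since $(\kappa+1)/\rho=\beta$, the right side is at most $C\,(z/\Delta+\bar w(u-z,u))^\beta$. So the $1/\beta$-variation of $U^1$ on $[s,t]$ is at most $C$. By (T2) there is $C_0=C_0(d,H,\rho,\gamma)\ge2$ such that
$$|J_{u,u'}|\le C_0\qquad\text{for all }u,u'\in[s,t]. \tag{3.5}$$

Now take $k=0$. With a suitable constant $c=c(H)$, define for a.e. $u$
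$$\theta_u=c\int_{-\infty}^u(u-y)^{-H-1/2}\,\dot U^0_y\,dy=c\,(H+\tfrac12)\int_0^\infty\frac{U^0_u-U^0_{u-z}}{z^{H+3/2}}\,dz.$$
The two expressions agree by Fubini's theorem. The constant is chosen, using the semigroup property of fractional integrals, so that
$$c_H\int_{-\infty}^u(u-y)^{H-1/2}\theta_y\,dy=U^0_u.$$
Superadditivity and $\rho\le2$ give $\int_{\mathbb R}\bar w(u-z,u)^{2/\rho}du\le\int_{\mathbb R}\bar w(u-z,u)\,du\le z$. By (3.4) and Minkowski's inequality,
$$\|\theta\|_{L^2(\mathbb R)}\le C\int_0^\infty(\Delta/z)^H\min(z/\Delta,1)^{H+\kappa/\rho}\,\frac{dz}z\le C(d,H,\rho,\gamma). \tag{3.6}$$

**Step 2: stopping times.** Fix an integer $K\ge2$ such that $\Lambda:=K^{\kappa/8}\ge4C_0^m$. Let $L\ge0$ be the least integer for which $\Delta_1:=h_0K^{-L}$ satisfies $C_1M^2\Delta_1^\kappa<1$. By minimality,
$$\Lambda^L\le C_KM. \tag{3.7}$$
Put $\sigma_0=0$ and $\sigma_n=\Delta_1+\dots+\Delta_n$, where
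$$\Delta_{n+1}=\min\Big(K\Delta_n,\ h_0,\ \inf\{z>0:z^\kappa w^X(\sigma_n,\sigma_n+z)\ge1\}\Big).$$
The $\sigma_n$ are bounded stopping times. By (3.2), $\Delta_n\ge\Delta_1$ and every interval $[\sigma_{n-1},\sigma_n]$ is admissible. With $\nu=\min\{n:\sigma_n\ge T\}$, Step 1 gives
$$\mathcal J(x)\le C_0^\nu. \tag{3.8}$$

Define the level of step $n$ by $j_n=\lfloor\log_K(\Delta_n/\Delta_1)\rfloor\in\{0,\dots,L\}$. There are two cases.

* If $\Delta_{n+1}=\min(K\Delta_n,h_0)$, put $D_{n+1}=0$. Then $j_{n+1}=\min(j_n+1,L)$.
* Otherwise put $D_{n+1}=j_n+2-j_{n+1}\ge1$. Then $w^X(\sigma_n,\sigma_{n+1})=\Delta_{n+1}^{-\kappa}$.

In particular, $D_2,\dots,D_n$ determine $j_1,\dots,j_n$.

**Step 3: Girsanov's theorem on two steps.** We claim that for $n\ge1$, $0\le j\le L$ and $k\ge1$, the event $E=\{j_n=j,\ D_{n+1}=k\}$ satisfies
$$\mathbb P(E\mid\mathcal F_{\sigma_{n-1}})\le C_K\varepsilon^{1/2}\Lambda^{-4k}. \tag{3.9}$$
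Write $\sigma=\sigma_{n-1}$ and $h=\Delta_1K^j\le h_0$. On $E$ we have $h\le\Delta_n<Kh$ and $\Delta_{n+1}<K^{3-k}h$. Hence, on $E$,
$$[\sigma_n,\sigma_{n+1}]\subset[\sigma+h,\sigma+2K^2h],\qquad w^X(\sigma_n,\sigma_{n+1})\ge(K^{3-k}h)^{-\kappa}. \tag{3.10}$$

Let $\theta$ be the sum of the two processes from Step 1 associated with $[\sigma_{n-1},\sigma_n]$ and $[\sigma_n,\sigma_{n+1}]$. It is progressively measurable and vanishes before $\sigma$. By (3.6), $\int|\theta|^2\le C$. Put
$$\mathcal E=\exp\Big(-\int\theta\,dW-\frac12\int|\theta|^2\Big),\qquad d\mathbb Q=\mathcal E\,d\mathbb P.$$
Under $\mathbb Q$, the process $\widetilde W=W^\sigma+\int_\sigma^{\sigma+\cdot}\theta$ is a Brownian motion independent of $\mathcal F_\sigma$. Consider
$$Z_t=X_\sigma+B_t-B_\sigma+\int_\sigma^{t\wedge\sigma_{n+1}}b(u,X_u)\,du,\qquad t\ge\sigma.$$
This path equals $X$ on $[\sigma,\sigma_{n+1}]$. By (2.1) and the choice of $\theta$, we have $Z_{\sigma+\cdot}=\tilde g+\widetilde G$. Here $\tilde g$ is $\mathcal F_\sigma$-measurable and $\widetilde G$ is built from $\widetilde W$.

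Apply (3.3) conditionally on $\mathcal F_\sigma$, with $2K^2$ in place of $K$. By (3.10) and Markov's inequality,
$$\mathbb Q(E\mid\mathcal F_\sigma)\le C_K\varepsilon K^{-\kappa k}=C_K\varepsilon\Lambda^{-8k}.$$
By Cauchy–Schwarz,
$$\mathbb P(E\mid\mathcal F_\sigma)^2\le\mathbb E[\mathcal E^{-1}\mid\mathcal F_\sigma]\ \mathbb Q(E\mid\mathcal F_\sigma)\le C\,\mathbb Q(E\mid\mathcal F_\sigma).$$
This proves (3.9), with a constant that does not depend on $M$, $h_0$ or $T$.

**Step 4: counting the steps.** Fix possible values $k_2,\dots,k_n$ of $D_2,\dots,D_n$. They determine the levels, say $\bar\jmath_1,\dots,\bar\jmath_n$. The event $E_i=\{j_{i-1}=\bar\jmath_{i-1},\,D_i=k_i\}$ belongs to $\mathcal F_{\sigma_i}$. When $k_i\ge1$, (3.9) bounds its probability given $\mathcal F_{\sigma_{i-2}}$.

Condition successively along the even indices, and separately along the odd indices. The geometric mean of the two bounds gives
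$$\mathbb P(D_i=k_i\text{ for }2\le i\le n)\le\prod_{i:\,k_i\ge1}C_K\varepsilon^{1/4}\Lambda^{-2k_i}.$$
Now choose $\varepsilon$ so that $C_K\varepsilon^{1/4}\le1$. Summing over all sequences, we obtain
$$\mathbb E\Lambda^{D_2+\dots+D_n}\le\Big(1+\sum_{k\ge1}\Lambda^{-k}\Big)^{n-1}\le2^{n-1}. \tag{3.11}$$

For every $i$ we have $j_{i+1}-j_i\ge1-D_{i+1}-1_{\{j_i=L\}}$. The equality $j_i=L$ means $\Delta_i=h_0$. On $\{\nu>n\}$ this happens for at most $T/h_0$ indices $i\le n$. So on this event
$$D_2+\dots+D_n\ge n-1-L-T/h_0.$$
By (3.11),
$$\mathbb P(\nu>n)\le2^n\Lambda^{L+1+T/h_0-n}.$$
Together with (3.7), (3.8) and $\Lambda\ge4C_0^m$, this gives
$$\mathbb E\mathcal J(x)^m\le\sum_{n\ge0}C_0^{m(n+1)}\,\mathbb P(\nu>n)\le C\Lambda^L\le CM.$$

Finally, suppose that $b$ and $v$ vanish for $t<2h_0$. Then $D_2=\dots=D_{L+1}=0$ and $\sigma_{L+1}\le2h_0$. The first $L+1$ steps contribute to neither (3.8) nor (3.11). Thus $\mathcal J(x)\le C_0^{(\nu-L-1)_+}$ and $\mathbb P(\nu>L+1+n)\le2^n\Lambda^{T/h_0-n}$. Hence $\mathbb E\mathcal J(x)^m\le C$. ∎

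The power of $M$ in Proposition 5 does not depend on $m$. This lets us take a supremum over initial points.

**Corollary 6.** *Let $0<\zeta\le1\le A$ and $M_n=2^{An}$. There is $\varepsilon=\varepsilon(A,\zeta,d,H,\rho,\gamma)>0$ with the following property. Suppose that, for large $n$, the pair $(b_n,v_n)$ satisfies (3.1) with $M=M_n$ and a fixed $h_0$, and that $v_n^r$ is $M_n$-Lipschitz in space. Let $\Psi^n$ be the flow of (1.2) with drift $b_n$. Then almost surely, for all large $n$, all $s,t\in[0,1]$ and all $|x|\le M_n$,*
$$|\nabla\Psi^n_{s,t}(x)|\le2^{\zeta n},\qquad \int_0^1v_n(u,\Psi^n_{s,u}(x)+B_u)^r\,du\le2^{\zeta n}.$$

*Proof.* Take $T=1$, and write $M=M_n$ and $Q=2^{\zeta n-1}\le M$. Take an $M^{-4}$-net of $\mathbb B_{M^2}$ with at most $CM^{6d}$ points. The probability that $\mathcal J_n>Q$ somewhere on the net is at most $CM^{6d+1}Q^{-m}$. This is summable in $n$ if $m$ is large in terms of $A,\zeta,d$. So almost surely $\mathcal J_n\le Q$ on the net for all large $n$.

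Let $x$ be a net point and $|y-x|\le M^{-4}$. For large $n$ we have $|y-x|\le(8MQ^2)^{-1}$. Denote the two linearisations by $J^x$ and $J^y$, and let $Z_t=\Psi^n_{0,t}(y)-\Psi^n_{0,t}(x)$. Variation of constants gives
$$|Z_t|\le Q|Z_0|+QM\sup_{u\le t}|Z_u|^2.$$
By continuity, $|Z_t|\le2Q|Z_0|$ on $[0,1]$. A second variation of constants gives
$$\sup|J^y|\le Q+Q\cdot M\cdot2Q|Z_0|\cdot\sup|J^y|\le Q+\tfrac14\sup|J^y|.$$
The integrals of $v_n^r$ along the two trajectories differ by at most $2MQ|Z_0|\le1$. Hence $\mathcal J_n\le2Q$ on $\mathbb B_{M^2}$. To conclude, note that a trajectory of $\Psi^n$ that meets $\mathbb B_M$ starts in $\mathbb B_{2M}$. ∎

## 4. Pathwise estimates

In this section $p,q$ are as in Theorem 1. Put
$$\mu=\frac1{2q},\qquad a=1-\frac\mu2,\qquad \vartheta=\frac\mu4,\qquad \eta=\frac{a\mu}4.$$
Then $\mu+a>1$ and $a+\vartheta<1$.

Let $S_\delta$ be spatial convolution with a standard nonnegative mollifier supported in $\mathbb B_\delta$, and let $S_0f=f$. Write $V_{s,t}(\psi)$ for the total variation of $\psi$ on $[s,t]$, and put
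$$f[\psi]_{s,t}=\int_s^tf(u,\psi_u+B_u)\,du.$$
A point $x$ is identified with the constant path.

**Lemma 7.** *Let $f$ be Borel with $\|f\|_{p,q}<\infty$. There are an increasing homeomorphism $\ell$ of $[0,1]$, depending only on $|f|$, and a random variable $\Xi_f$ with $\mathbb E\Xi_f\le C\|f\|_{p,q}$, such that the following holds almost surely.*

*Let $R\ge1$, $\delta,\delta'\in[0,1]$, $s\le t$ and $x,y\in\mathbb B_R$. Let $\psi:[s,t]\to\mathbb B_R$ be continuous and of bounded variation. Then $f(\cdot,\psi+B)$ is integrable and, with $\Xi=\Xi_fR^\vartheta$ and $\ell_{s,t}=\ell(t)-\ell(s)$,*
$$|S_\delta f[x]_{s,t}|\le\Xi\,\ell_{s,t}^\mu, \tag{4.1}$$
$$|S_\delta f[x]_{s,t}-S_{\delta'}f[y]_{s,t}|\le\Xi\max(|x-y|,\delta,\delta')^a, \tag{4.2}$$
$$|S_\delta f[\psi]_{s,t}-S_\delta f[\psi_s]_{s,t}|\le\Xi\,\ell_{s,t}^\mu V_{s,t}(\psi)^a. \tag{4.3}$$

*Proof.* By homogeneity assume $\|f\|_{p,q}=1$, and put $\ell(t)=\frac12(t+\|f\|^q_{p,q;[0,t]})$. If the norm is zero, take $\ell(t)=t$ and $\Xi_f=0$, and go directly to Step 2.

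**Step 1: $\delta>0$.** The function $F=S_\delta f$ is regular. Condition on $\mathcal F_s$, and apply (2.1), (2.3) and (2.4) on the intervals $[s+h,s+2h]$ with $h=2^{-i}(t-s)$, $i\ge1$. This gives $\mathbb E_s|F[x]_{s,t}|\le C\ell_{s,t}^{1/q}$. With $a'=(1+a)/2$, it also gives
$$\mathbb E_s|F[x]_{s,t}-F[y]_{s,t}|\le C\ell_{s,t}^{1/q}\sum_{i\ge1}\min(2^{-iH},|x-y|)\le C\ell_{s,t}^{1/q}|x-y|^{a'}.$$
By (T5), the same bounds hold in every $L^m(\Omega)$.

Apply Kolmogorov's criterion on each unit ball, first in $x$ and then in the time variable $\ell(t)$. Sum the $m$-th moments over a lattice of such balls, with weights $(1+|x|)^{-m\vartheta}$ and $m\vartheta>d$. It follows that
$$[\![F]\!]:=\sup_{R\ge1}\ \sup_{s<t}\ R^{-\vartheta}\,\ell_{s,t}^{-\mu}\,\|F[\cdot]_{s,t}\|_{C^a(\mathbb B_R)}$$
satisfies $\mathbb E[\![F]\!]\le C$, uniformly in $\delta$.

Put $\Xi_f=C'\liminf_k[\![S_{1/k}f]\!]$, with $C'$ a large constant. By Fatou's lemma, $\mathbb E\Xi_f\le C$. We have $S_\delta f[\cdot]=\lim_kS_\delta(S_{1/k}f[\cdot])$ pointwise. Hence $[\![S_\delta f]\!]\le2\Xi_f/C'$ for all $\delta\in(0,1]$ simultaneously.

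This proves (4.1) for $\delta>0$. To get (4.3) for $\delta>0$, apply (T3) to $A_{s,t}=S_\delta f[\psi_s]_{s,t}$. Its Riemann sums converge to $S_\delta f[\psi]_{s,t}$ because $S_\delta f$ is regular.

**Step 2: $\delta=0$.** Fix an integer $N$ and let $\tilde f=f1_{\{|x|\le N\}}$. For each $k$ there are a continuous compactly supported function $c_k$ and a lower semicontinuous function $g_k$ such that
$$|\tilde f-c_k|\le g_k\ \text{ everywhere},\qquad \|g_k\|_{p,q}\le2^{-k}.$$
Indeed, choose $c_k$ by density, using $p,q<\infty$. Write $|\tilde f-c_k|$ as a countable positive combination of indicators of Borel sets, and replace these sets by slightly larger open sets.

Step 1 applies to $g_k$, and $\Xi_{g_k}\to0$ almost surely because $\sum_k\mathbb E\Xi_{g_k}<\infty$. For every continuous $\psi$ of bounded variation and every $\delta>0$, (4.1) and (4.3) give $S_\delta g_k[\psi]_{s,t}\le C_\psi\Xi_{g_k}$. By lower semicontinuity, $g_k\le\liminf_{\delta\to0}S_\delta g_k$. So Fatou's lemma gives the same bound for $g_k[\psi]_{s,t}$. Moreover,
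$$|\tilde f-S_\delta\tilde f|\le g_k+S_\delta g_k+|c_k-S_\delta c_k|.$$
Take $N\ge1+\sup|\psi+B|$, let $\delta\to0$, and then let $k\to\infty$. We find that $S_\delta f(\cdot,\psi+B)\to f(\cdot,\psi+B)$ in $L^1$. The exceptional null set does not depend on $\psi$.

Therefore (4.1), (4.3) and the bound on $[\![S_\delta f]\!]$ extend to $\delta=0$. By Fubini's theorem, $S_\delta f[\cdot]=S_\delta(f[\cdot])$. So (4.2) follows from the Hölder bound on $f[\cdot]$. ∎

We record a consequence. Given $z\in(0,1]$, split $[s,t]$ into $N=\lceil z^{-a/2}\rceil$ intervals $[t_i,t_{i+1}]$ of equal $\ell$-length. For any numbers $V_i\ge0$, Hölder's inequality gives
$$\sum_i\ell_{t_i,t_{i+1}}^\mu V_i^a\le N^{-\mu/2}\Big(\sum_iV_i\Big)^a\le z^\eta\Big(\sum_iV_i\Big)^a,\qquad\text{and also}\quad Nz^a\le2z^\eta. \tag{4.4}$$
Let $\psi,\chi$ be continuous paths in $\mathbb B_R$ with variation at most $V$, where $V\ge1$. Suppose $\delta$, $\delta'$ and $\|\psi-\chi\|_\infty$ are all at most $z$. Applying (4.2) and (4.3) on each interval, we obtain
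$$|S_\delta f[\psi]_{s,t}-S_{\delta'}f[\chi]_{s,t}|\le4\,\Xi_fR^\vartheta\,Vz^\eta. \tag{4.5}$$

The next lemma compares an arbitrary path with a mollified flow. It holds on the event where Lemma 7 holds for both $f$ and $|f|$.

**Lemma 8.** *Let $f$ be a vector field with $\|f\|_{p,q}<\infty$. Let $0<\delta\le1$, $0\le\delta'\le\delta$ and $R\ge1$. Let $\Psi$ be the flow of (1.2) with drift $S_\delta f$, and put $\Xi=(1+\Xi_f+\Xi_{|f|})(R+1)^\vartheta$. Suppose that $\Xi\delta^\eta\le\frac14$, and that $|\nabla\Psi_{u,u'}|\le Q$ on $\mathbb B_{R+1}$ for all $u,u'$. Then for every absolutely continuous $\psi:[s,t]\to\mathbb B_R$ and every $u\in[0,1]$,*
$$|\Psi_{t,u}(\psi_t)-\Psi_{s,u}(\psi_s)|\le Q\Big(\int_s^t\big|\dot\psi-S_{\delta'}f(\cdot,\psi+B)\big|+7\,\Xi^2\big(1+V_{s,t}(\psi)\big)\delta^\eta\Big).$$

*Proof.* Use the partition in (4.4) with $z=\delta$. Put $V=1+V_{s,t}(\psi)$, $\chi^i=\Psi_{t_i,\cdot}(\psi_{t_i})$ and $V_i=V_{t_i,t_{i+1}}(\chi^i)$.

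We first bound the $V_i$. On any interval, the variation of $\chi^i$ is at most $S_\delta|f|[\chi^i]$. As long as its variation from $t_i$ is at most $1$, (4.1) and (4.3) bound it on $[t_i,t_{i+1}]$ by $2\Xi N^{-\mu}\le\frac12$. By continuity, $V_i\le\frac12$, and $\chi^i$ stays in $\mathbb B_{R+1}$ on this interval.

The paths $\chi^i$ and $\psi$ agree at $t_i$. Applying (4.3) to both gives
$$V_i\le S_\delta|f|[\psi]_{t_i,t_{i+1}}+\Xi\,\ell_{t_i,t_{i+1}}^\mu\big(V_i^a+V_{t_i,t_{i+1}}(\psi)^a\big).$$
By (4.1), (4.3) and (4.4), the sum $\Sigma=\sum_iV_i$ satisfies $\Sigma\le2\Xi V+\frac14(\Sigma^a+V)$. Hence $\Sigma\le4\Xi V$.

Next,
$$\psi_{t_{i+1}}-\chi^i_{t_{i+1}}=\int_{t_i}^{t_{i+1}}\big(\dot\psi-S_{\delta'}f(\cdot,\psi+B)\big)+\big(S_{\delta'}f[\psi]-S_\delta f[\chi^i]\big)_{t_i,t_{i+1}}.$$
By (4.2)–(4.4), the absolute values of the last terms sum to at most $\Xi\delta^\eta(V+4\Xi V+2)\le7\Xi^2V\delta^\eta$.

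Finally, by the flow property,
$$\Psi_{t,u}(\psi_t)-\Psi_{s,u}(\psi_s)=\sum_i\Big(\Psi_{t_{i+1},u}(\psi_{t_{i+1}})-\Psi_{t_{i+1},u}(\chi^i_{t_{i+1}})\Big).$$
Each map $\Psi_{t_{i+1},u}$ is $Q$-Lipschitz on $\mathbb B_{R+1}$, which proves the lemma. ∎

## 5. Proofs of Theorem 1 and Corollary 2

From now on, constants in pathwise estimates may depend on $\omega$ and $R$, but not on $n$.

**Approximation.** Let $\delta_n=2^{-n}$ and $b_n=S_{\delta_n}b$, and let $\Psi^n$ be the corresponding flow. The first bound in (3.1) holds with $M_n=2^{(d+3)n}$ for large $n$. By (2.3), $\mathcal N(b_n;I)\le C\|b\|_{p,q;I}$. Since $q<\infty$, this is below any prescribed $\varepsilon$ for all $|I|\le h_0$, provided $h_0$ is small. Corollary 6 with $v_n=0$ shows that almost surely, for all large $n$,
$$|\nabla\Psi^n_{s,t}(x)|\le2^{\eta n/2}\qquad\text{for }s,t\in[0,1],\ |x|\le M_n. \tag{5.1}$$

Consider a trajectory of $\Psi^n$ that meets $\mathbb B_R$, and let $V$ be its variation on $[0,1]$. By (4.1) and (4.3) for $|b|$,
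$$V\le\Xi_{|b|}(R+V)^\vartheta(1+V^a).$$
Since $a+\vartheta<1$, we get $V\le C$. So all such trajectories stay in a ball $\mathbb B_{R'}$ that does not depend on $n$.

**Existence.** Apply Lemma 8 to trajectories of $\Psi^{n+1}$, with $f=b$, $\delta=\delta_n$, $\delta'=\delta_{n+1}$ and $u\in\{s,t\}$. By (5.1),
$$\sup_{s,t\in[0,1],\,|x|\le R}|\Psi^{n+1}_{s,t}(x)-\Psi^n_{s,t}(x)|\le C2^{-\eta n/2}.$$
Hence $\Psi^n$ converges locally uniformly to a flow $\Psi$, whose trajectories have bounded variation. By Lemma 7 and (4.5), they solve (1.2).

Put $\Phi_{s,t}(x)=\Psi_{s,t}(x-B_s)+B_t$. This flow has property 1. The corresponding maps $\Phi^n_{s,t}$ are measurable functions of the increments of $B$ between $s$ and $t$, and so is their limit.

**Uniqueness.** Let $\psi$ be any solution of (1.2) on $[s,t]$. Lemma 8 with $\delta'=0$ gives
$$|\psi_t-\Psi^n_{s,t}(\psi_s)|\le C_\psi2^{-\eta n/2}\to0.$$
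This proves property 2.

**Sobolev regularity.** Fix $m$ and choose $h_0$ accordingly. Start the equation at time $-2$, with zero drift on $[-2,0)$. The noise $B_{\cdot-2}-B_{-2}$ is again a fractional Brownian motion. The last assertion of Proposition 5, with $T=3$, gives
$$\sup_{n,x}\mathbb E\,\mathcal J_n(x-B_{-2})^{m+d}<\infty,$$
where $\mathcal J_n$ refers to the original equation on $[0,1]$. Integrate against $e^{-|x|}dx$ and use Fatou's lemma. Almost surely there is a subsequence along which $\mathcal J_n$ is bounded in $L^{m+d}_{\rm loc}$. Along this subsequence, the change of variables $y=\Psi^n_{0,s}(x)$ gives
$$\sup_{s,t}\int_{\mathbb B_R}|\nabla\Psi^n_{s,t}(y)|^m\,dy\le\int_{\mathbb B_{R'}}\mathcal J_n(x)^{m+d}\,dx\le C. \tag{5.2}$$
Property 3 follows by weak lower semicontinuity. ∎

*Proof of Corollary 2.* Let $p'$ be the conjugate exponent of $p$. Work along a subsequence for which (5.2) holds with some $m\ge2dp'$. Note that $b_n^*\to b^*$ in $L^1_tL^p_{\rm loc}$.

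The functions $u_n(t)=u_0\circ\Psi^n_{t,0}$ solve the transport equation with field $b^*_n$. They converge locally uniformly to $u(t)=u_0\circ\Psi_{t,0}$, and their gradients converge weakly-$*$ in $L^\infty_tL^{p'}_{\rm loc}$. So $u$ is a solution. It lies in the stated class by property 3.

Conversely, let $u$ be any solution in this class. Mollify $u$ in space, differentiate along $\Psi^n$, change variables, and remove the mollification. This gives
$$\int_{\mathbb B_R}|u(t,\Psi^n_{0,t}(x))-u_0(x)|\,dx\le\int_0^1\!\!\int_{\mathbb B_{R'}}|b_n^*-b^*|\,|\nabla u|\,|\nabla\Psi^n_{s,0}|^d\,dy\,ds.$$
The right side tends to zero by (5.2) and Hölder's inequality with exponents $p,2p',2p'$. By continuity, $u(t)\circ\Psi_{0,t}=u_0$. ∎

## 6. Proof of Theorem 3

We apply Section 4 only to bounded functions, with one fixed pair $(p,q)$ satisfying (A) and (B). Thus $\eta$ depends only on $d$ and $H$. For $n,k\ge1$ put
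$$f_n=b\,1_{\{|b|\le2^n\}},\qquad e_k=1_{\{2^{k-1}<|b|\le2^k\}},\qquad \delta_n=2^{-8n/\eta},$$
$$b_n=S_{\delta_n}f_n,\qquad v_n=(S_{\delta_n}|f_n|^r)^{1/r}.$$
By Lemma 7 and the Borel–Cantelli lemma, almost surely
$$\Xi_{f_n}+\Xi_{|f_n|}\le C4^n,\qquad \Xi_{e_k}\le C2^k.$$
Put $\eta_1=\eta(r-1)/4$ and $A'=\lceil3/\eta_1\rceil$. Fix $\zeta>0$ so small that
$$\zeta\le\eta_1,\qquad \zeta<\lambda-1,\qquad \lambda':=r-\zeta A'>\lambda,\qquad \frac{r-1}{r-1+2\zeta}\ge\alpha .$$

Take $\gamma=1-H$ in Section 3. By Jensen's inequality, $\mathcal N(b_n;I)$ and $\mathcal M(v_n;I)$ are both at most $\mathcal M(b;I)$. The other hypotheses of Corollary 6 hold with $A=3+16/\eta$. Let $\varepsilon_*$ be the constant given by that corollary.

Fix $s\in[0,1]$ and $|x|\le R$. All constants below are uniform in $(s,x)$. Write
$$\psi^n=\Psi^n_{s,\cdot}(x),\qquad I_{k,n}=S_{\delta_n}e_k[\psi^n]_{0,1}.$$
For $k\le n$ we have $e_k\le2^{-r(k-1)}|f_n|^r$. Also $|f_n|\le1+|f_n|^r$. So Corollary 6 gives
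$$I_{k,n}\le C2^{\zeta n-rk}\quad(k\le n),\qquad V_{0,1}(\psi^n)\le C2^{\zeta n}. \tag{6.1}$$

**Convergence.** For large $n$, the path $\psi^{n+1}$ has variation at most $2^{n+1}$ and stays in $\mathbb B_{2^{n+2}}$. Apply Lemma 8 on this ball, with $f=f_n$, $\delta=\delta_n$ and $\delta'=\delta_{n+1}$. There $\Xi\le C8^n$ and $\delta^\eta=2^{-8n}$. Using (6.1), we get
$$\|\psi^{n+1}-\psi^n\|_\infty\le2^{\zeta n}\big(2^{n+1}I_{n+1,n+1}+C2^{-n}\big)\le C2^{-(r-1)n/2}. \tag{6.2}$$
So $\Psi^n$ converges locally uniformly to a flow $\Psi$, and the paths $\psi^n$ stay in a fixed ball. For all $n$ and all $x,y\in\mathbb B_R$,
$$|\Psi_{s,t}(x)-\Psi_{s,t}(y)|\le C\big(2^{\zeta n}|x-y|+2^{-(r-1)n/2}\big).$$
Optimising in $n$ gives $\alpha$-Hölder continuity. The flow $\Phi$ is defined, and its measurability is checked, as in Section 5.

**The limit is a solution.** Let $\psi=\lim\psi^n$. By (4.5) applied to $e_k$, together with (6.1) and (6.2),
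$$|I_{k,n+1}-I_{k,n}|\le C2^k\,2^{\zeta n}\,2^{-2\eta_1n}\le C2^{k-\eta_1n}.$$
For $k\le n\le A'k$ use (6.1). For $n>A'k$ the last display gives $I_{k,n}\le I_{k,A'k}+C2^{-2k}$. In both cases,
$$I_{k,n}\le C2^{-\lambda'k}\qquad(n\ge k). \tag{6.3}$$

It follows that $V_{0,1}(\psi^n)\le1+\sum_{k\le n}2^kI_{k,n}\le C$. So $\psi$ has bounded variation, and (4.5) gives
$$e_k[\psi]_{0,1}=\lim_nI_{k,n}\le C2^{-\lambda'k}.$$
Since $\lambda'>\lambda$, we conclude that $b(\cdot,\psi+B)\in L^\lambda$.

For $t\le t'$ and $n\ge k$, (6.3) also gives
$$\big|\psi^n_{t'}-\psi^n_t-S_{\delta_n}f_k[\psi^n]_{t,t'}\big|\le\sum_{k<j\le n}2^jI_{j,n}\le C2^{-(\lambda'-1)k}.$$
Let $n\to\infty$ using (4.5), and then let $k\to\infty$ by dominated convergence. This shows that $\psi$ solves (1.2).

**Uniqueness.** Let $\chi$ be any solution of (1.2) on an interval $[s,t]$ with $\dot\chi\in L^\lambda$. Then
$$\int_s^t\big|\dot\chi-f_n(\cdot,\chi+B)\big|=\int_{\{|\dot\chi|>2^n\}}|\dot\chi|\le C_\chi2^{-(\lambda-1)n}.$$
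Lemma 8 with $f=f_n$, $\delta=\delta_n$ and $\delta'=0$ gives
$$|\chi_t-\Psi^n_{s,t}(\chi_s)|\le C_\chi2^{\zeta n}\big(2^{-(\lambda-1)n}+2^{-n}\big).$$
This tends to zero because $\zeta<\lambda-1<1$. Hence $\chi_t=\Psi_{s,t}(\chi_s)$. ∎

## References

[ALL] L. Anzeletti, K. Lê, C. Ling, *Path-by-path uniqueness for stochastic differential equations under Krylov–Röckner condition*, arXiv:2304.06802.

[AMP] O. Amine, A.-R. Mansouri, F. Proske, *Well-posedness of the deterministic transport equation with singular velocity field perturbed along fractional Brownian paths*, arXiv:2003.06200.

[BLM] O. Butkovsky, K. Lê, T. Matsuda, *Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts*, arXiv:2611.16344.

[CG] R. Catellier, M. Gubinelli, *Averaging along irregular curves and regularisation of ODEs*, Stochastic Process. Appl. 126 (2016).

[CLL] T. Cass, C. Litterer, T. Lyons, *Integrability and tail estimates for Gaussian rough differential equations*, Ann. Probab. 41 (2013).

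[D] A. M. Davie, *Uniqueness of solutions of stochastic differential equations*, Int. Math. Res. Not. (2007).

[FV] P. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press, 2010.

[GG] L. Galeati, M. Gerencsér, *Solution theory of fractional SDEs in complete subcritical regimes*, arXiv:2207.03475.

[GY] J. Gu, Q. Yu, *Strong existence for SDEs with singular drifts driven by fractional Brownian motion*, arXiv:2602.04303.

[K] N. V. Krylov, *On strong solutions of Itô's equations with $\sigma\in W^1_d$ and $b\in L_d$*, Ann. Probab. 49 (2021).

[KR] N. V. Krylov, M. Röckner, *Strong solutions of stochastic equations with singular time dependent drift*, Probab. Theory Related Fields 131 (2005).

[L1] K. Lê, *A stochastic sewing lemma and applications*, Electron. J. Probab. 25 (2020).

[L2] K. Lê, *Quantitative John–Nirenberg inequality for stochastic processes of bounded mean oscillation*, arXiv:2210.15736.

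[LZ] D. Luo, G. Zhao, *Strong solvability and its failure for critical SDEs*, arXiv:2610.41128.

[RZ] M. Röckner, G. Zhao, *SDEs with critical time dependent drifts: strong solutions*, arXiv:2103.05803.

[S] A. V. Shaposhnikov, *Some remarks on Davie's uniqueness theorem*, Proc. Edinb. Math. Soc. 59 (2016).

[vBE] B. von Bahr, C.-G. Esseen, *Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$*, Ann. Math. Statist. 36 (1965).
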